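# Toral manifolds of positive scalar curvature with odd order fundamental groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hanke proved that closed nonspin manifolds of dimension at least five with odd order abelian fundamental group admit positive scalar curvature, provided they are atoral. We remove the atorality hypothesis above a dimension bound that depends only on the exponent of the group. For $(\mathbb Z/p)^r$ the bound is $2p-1$, and the spin case is included. This proves the Gromov–Lawson–Rosenberg conjecture for all elementary abelian $3$-groups in all dimensions at least five. It also answers a question of Gromov and Hanke.

## 1. Introduction

We write *psc* for positive scalar curvature. A closed oriented $n$-manifold $M$ is *$p$-toral* if
$$\langle c_1\cup\dots\cup c_n,[M]\rangle\ne0$$
for some $\ell\geq1$ and some $c_i\in H^1(M;\mathbb Z/p^\ell)$. Otherwise it is *$p$-atoral*.

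For fundamental groups of odd order and $n\ge5$, the Gromov–Lawson–Rosenberg conjecture says that $M$ admits a psc metric whenever its universal cover does [H21, Conjecture 1.2].

### Previous results

The best results known for abelian groups of odd order are the following. In both, $M$ is closed and connected, of dimension at least five.

* **(H1)** (Hanke [H21, Theorem 1.1].) If $M$ is nonspin, $\pi_1M$ is abelian of odd order, and $M$ is $p$-atoral for all $p$ dividing $|\pi_1M|$, then $M$ admits a psc metric.
* **(H2)** (Botvinnik–Rosenberg [BR], Hanke [H16, Theorem 7.2].) If $M$ is spin and $p$-atoral, with $\pi_1M=(\mathbb Z/p)^r$ and $p$ odd, then $M$ admits a psc metric if and only if $\alpha(M)=0\in KO_n$.

Atorality is automatic when $n$ exceeds the rank of the group. The toral case has remained open for every odd prime; for $p=2$ see Joachim [J]. Hanke suggested that $p$-toral manifolds might never admit psc metrics when $p$ is odd [H21, Remark 1.4(vii)]. Gromov and Hanke [GH] proved this in dimension three, for $\mathbb Z/p$ coefficients. They asked whether there is any toral psc manifold of dimension $n\ge4$ with fundamental group $(\mathbb Z/p)^n$, $p$ odd.

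### New results

For an odd prime $p$ put
$$\nu(p)=2p-1,\qquad \nu(p^a)=p^{2a}\quad(a\ge2).$$
Abelian groups are written additively, and $\operatorname{rk}$ denotes the minimal number of generators.

**Theorem A.** *Let $M$ be a closed connected manifold of dimension $n\ge5$ whose fundamental group $\pi$ has odd order and abelian Sylow subgroups $P_p$. Let $M_p$ be the cover corresponding to $P_p$. Suppose that for each prime $p$ dividing $|\pi|$, at least one of the following holds:*

1. *$M_p$ is $p$-atoral;*
2. *$n\ge \nu(p^a)+\operatorname{rk}(p^aP_p)$ for some $a\ge1$.*

*If $M$ is nonspin, it admits a psc metric. If $M$ is spin and all $P_p$ are elementary abelian, it admits a psc metric if and only if $\alpha(M)=0$.*

For abelian $\pi$, alternative 1 is the hypothesis of (H1), by [H21, Remark 1.4(iv)]. The new content is alternative 2, which involves only the dimension and the group.

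**Corollary B.**

1. *Every closed connected nonspin manifold whose fundamental group is abelian of odd order and exponent $E$, and whose dimension is at least $\max(5,E^2)$, admits a psc metric.*
2. *For odd $p$, the Gromov–Lawson–Rosenberg conjecture holds for $(\mathbb Z/p)^r$, for every $r$, in dimensions $n\ge2p-1$. In particular it holds for $(\mathbb Z/3)^r$ in all dimensions $n\ge5$.*
3. *For odd $p$ and $n\ge2p-1$ there is a closed $p$-toral spin psc $n$-manifold with fundamental group $(\mathbb Z/p)^n$.*

The main work is to prove the following. Give $T^n$ the product of the bounding spin structures on its circles.

**Theorem C.** *Let $m=p^a$ with $p$ odd, and let $n\ge\nu(m)$. The standard map $T^n\to B(\mathbb Z/m)^n$ is spin bordant to a map from a psc manifold.*

Section 3 proves this for $a=1$ by an explicit bordism. Sections 4 and 5 treat $a\geq 2$ by an independent argument. Section 6 deduces Theorem A.

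We do not settle the toral case below these dimension bounds, nor the general spin case for Sylow subgroups that are not elementary abelian.

## 2. Conventions

A bordism class is *positive* if it has a psc representative. Positive classes form a subgroup. They are preserved by induced maps, by finite covers, and by products with arbitrary closed manifolds. We use three standard results.

* **Surgery theorem** [GL]. Psc metrics survive surgeries of codimension at least three, unchanged away from the surgery. The same holds for invariant metrics and equivariant surgeries [H08, Theorem 2].
* **Bordism theorem** (see [RS]). Let $M$ be closed and connected, of dimension $n\ge5$, and either spin or oriented with nonspin universal cover. Then $M$ admits a psc metric if and only if its class in $\Omega_n^{\rm Spin}(B\pi_1M)$, respectively $\Omega_n^{\rm SO}(B\pi_1M)$, is positive.
* **Simply connected case** [GL, S92]. A closed simply connected manifold of dimension at least five admits a psc metric if it is nonspin, or spin with $\alpha=0$.

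In Sections 3–5, fix $m=p^a$ with $p$ odd, and put
$$C=\mathbb Z/m\subset S^1,\qquad \Omega_*=\Omega_*^{\rm Spin}\otimes\mathbb Z_{(p)}\cong\Omega_*^{\rm SO}\otimes\mathbb Z_{(p)}.$$
Classes in $\Omega_*$ do not depend on the choice of spin structure.

Let $e\in\Omega_1(BC)=C$ be the standard generator, and let $e^n\in\Omega_n(BC^n)$ be its external power. The integral class in Theorem C is killed by $m$. It therefore suffices to show that $e^n$ is positive after localization at $p$. If $e^n$ is positive, so are all higher powers.

## 3. Theorem C for $m=p$

We show that a certain free action on a union of tori bounds an action without fixed sets of codimension two. The following lemma, in the spirit of [H08, §3], then produces the metric.

**Lemma 3.1.** *Let a finite abelian group $H$ act on a compact manifold $W$, freely on $\partial W$. Suppose the fixed set of every nontrivial element has codimension at least three everywhere. Then there is a compact invariant codimension-zero submanifold $W'\subset W$ on which $H$ acts freely, such that $\partial W'=\partial W\sqcup B$ and $B$ has an invariant psc metric.*

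*Proof.* Suppose $W'$ has all these properties except freeness. Initially take $W'=W$ and $B=\emptyset$.

Let $J\neq0$ be a maximal isotropy group in $W'$. Its fixed set $F$ is a compact neat submanifold with $\partial F\subset B$, and $H/J$ acts freely on $F$. Choose a handle decomposition of $F/H$ relative to $\partial F/H$, lift it to $F$, and thicken it by the normal bundle.

This builds the union of a collar of $B$ and a tubular neighbourhood of $F$ by attaching handles $H\times_J(D^q\times D(V))$ to the collar. Each $V$ contains the normal representation of $F$, so $\dim V\ge3$.

Remove this union from $W'$. The new boundary arises from $B$ by equivariant surgeries of codimension at least three, so it has an invariant psc metric. The isotropy group $J$ no longer occurs. After finitely many steps the action is free. ∎

Let $m=p$ and $k=p-1$.

**A surface.** Let $\Sigma=\mathbb CP^1\setminus\{z^p=-1\}$, with $C$ acting by rotations. Identify a neighbourhood of the punctures equivariantly with $C\times S^1\times[1,\infty)$, where $C$ translates the first factor. Denote the first coordinate by $d(z)$. Extend the last coordinate to a smooth invariant proper function $\rho:\Sigma\to[0,\infty)$, with $\rho<1$ outside this neighbourhood.

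The map
$$\{(u,w)\in\mathbb C^2:u^p+w^p=1\}\longrightarrow\Sigma,\qquad (u,w)\mapsto u/w, \tag{1}$$
is a principal $C$-bundle. The rotations lift to it by $(u,w)\mapsto(\zeta u,w)$, commuting with deck transformations. Since $w^p=(1+z^p)^{-1}$, the monodromy around every puncture is the same generator. We normalize it to be $1\in C$.

**The bordism.** Cover $T^k$ by $p=k+1$ open sets $U_1,\dots,U_p$ with contractible components. For example, triangulate $T^k$ and let $U_i$ be the union of the open stars, in the barycentric subdivision, of the barycentres of the $(i-1)$-simplices. Choose smooth functions $\lambda_i:T^k\to[0,1]$ supported in $U_i$, with $\max_i\lambda_i\equiv1$. Define
$$\Phi:T^k\times\mathbb R\times\Sigma^p\to\mathbb R^p,\qquad \Phi_i(t,\tau,z)=\rho(z_i)+4\tau\lambda_i(t).$$
Choose a regular value $c\in(2,3)^p$ and put
$$W=\Phi^{-1}(c)\cap\{\tau\ge0\}.$$

On $W$ we have $\tau<1$ and $\rho(z_i)<3$, so $W$ is compact. The value $c$ is also regular for $\Phi|_{\tau=0}$. Thus $W$ is a stably parallelizable $2p$-manifold with
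$$\partial W=T^k\times(C\times S^1)^p.$$

The group $C^p$ acts on $W$ by rotations, preserving orientation. We use the subgroup
$$H=\Big\{h\in C^p:\sum_i h_i=0\Big\},$$
which acts freely on $\partial W$.

A nonzero $h\in H$ has at least two nonzero coordinates $h_i,h_l$. At a fixed point of $h$, rotation invariance forces the differential of $\rho$ to vanish at $z_i$ and $z_l$. The tangent space of $W$ therefore contains $T_{z_i}\Sigma\oplus T_{z_l}\Sigma$, in which $h$ fixes no nonzero vector. So the fixed set of $h$ has codimension at least four.

**An equivariant bundle.** Consider the local system of $\mathbb F_p$-vector spaces
$$L=(\mathbb R^k\times C^k\times C)/\mathbb Z^k\to T^k,\qquad u\cdot(t,v,d)=(t+u,v-du,d).$$
Call the last coordinate the *degree*. The elements of degree $d$ form a principal $C^k$-bundle $L_d$, whose monodromy is $d$ times the standard one. Choose a section $v_i$ of $L_1$ over each $U_i$.

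For $S\subset\{1,\dots,p\}$ put
$$W_S=\{(t,\tau,z)\in W:\ t\in U_i\text{ for }i\in S,\ \ \rho(z_i)>1\text{ for }i\notin S\}.$$
These open invariant sets cover $W$, because $t\notin U_i$ implies $\rho(z_i)=c_i>1$. Write $d_i=d(z_i)$ where this is defined.

Over $W_S$ take the principal $C^k$-bundle whose fibre consists of the elements $\xi\in L_t$ of degree $\sum_{i\notin S}d_i$. Glue these bundles over $W_S\cap W_{S'}$ by
$$\xi\longmapsto \xi+\sum_{i\in S\setminus S'}d_iv_i-\sum_{i\in S'\setminus S}d_iv_i. \tag{2}$$
Every term is defined on the overlap and the degrees match. The coefficient of $d_iv_i$ is $1_S(i)-1_{S'}(i)$, so the cocycle condition holds.

Lift the action of $h\in H$ over $W_S$ by
$$\xi\longmapsto\xi-\sum_{i\in S}h_iv_i. \tag{3}$$
This changes the degree by $-\sum_{i\in S}h_i=\sum_{i\notin S}h_i$, as required. Since $h$ replaces $d_i$ by $d_i+h_i$, applying (2) and (3) in either order gives
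$$\xi+\sum_{i\in S\setminus S'}d_iv_i-\sum_{i\in S'\setminus S}d_iv_i-\sum_{i\in S'}h_iv_i.$$
We obtain an $H$-equivariant principal $C^k$-bundle over $W$. Together with the $p$ pullbacks of (1), it gives an $H$-equivariant principal $C^{2p-1}$-bundle.

**Conclusion.** Apply Lemma 3.1. The bundle descends to $W'/H$. This manifold is spin, because its odd-degree cover $W'$ is spin. Hence $\partial W/H\to BC^{2p-1}$ represents a positive class.

We have $\partial W\subset W_\emptyset$, where (3) leaves $\xi$ unchanged. Consequently
$$\partial W/H=\bigsqcup_{d\in C}T^k\times T^p,\qquad d=\sum_i d_i.$$
All components have the same orientation, and the monodromy on component $d$ is $\operatorname{diag}(d,\dots,d,1,\dots,1)$, with $k$ entries equal to $d$. Up to an overall sign, the class is therefore
$$\sum_{d=0}^{p-1}d^{\,p-1}\,e^{2p-1}=-e^{2p-1}.$$
This proves Theorem C for $m=p$. ∎

## 4. Relative groups and a shear identity

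We use Stolz's relative groups [S98] (see also [SZ]), in a version with faces.

An *ad* $\mathbf X=(X;(X_i)_{i\in I})$ is a space with finitely many subspaces. An *$n$-cycle* in $\mathbf X$ consists of:

* a compact spin $n$-manifold $W$ with corners and compatible collars, whose boundary is divided into possibly empty faces $\partial_iW$ ($i\in I$) and $\partial_+W$, each corner of codimension $q$ lying in $q$ distinct faces;
* a map $W\to X$ taking $\partial_iW$ into $X_i$;
* a psc metric on $\partial_+W$, of product form near its faces.

A *null-bordism* is such an object of dimension $n+1$ with one further face, equal to the given cycle. Let $R_n(\mathbf X)$ be the resulting bordism group, localized at $p$. Homotopies of maps and isotopies of metrics do not change classes.

Requiring $\partial_+=\emptyset$ throughout defines $\Omega_n(\mathbf X)$. For CW ads this is the usual group $\Omega_n(X,\bigcup X_i)$. By definition,
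$$x\in\Omega_n(X)\text{ is positive}\iff x\text{ vanishes in }R_n(X).$$

An $R$-class can be multiplied, on either side, by an $\Omega$-class: give the $\Omega$-factor a sufficiently large metric of product form near its faces. These products are natural, bilinear and associative, and compatible up to sign with taking faces.

**Lemma 4.1.** *Fix $i\in I$. Put $\mathbf X'=(X;(X_l)_{l\ne i})$ and $\mathbf X_i=(X_i;(X_i\cap X_l)_{l\ne i})$. The following sequence is exact, where $\partial$ takes the $i$-th face:*
$$\cdots\to R_n(\mathbf X_i)\xrightarrow{\delta}R_n(\mathbf X')\xrightarrow{q}R_n(\mathbf X)\xrightarrow{\partial}R_{n-1}(\mathbf X_i)\to\cdots$$

*Proof.* A cycle in $\mathbf X$ is the same thing as a null-bordism in $\mathbf X'$ of a cycle in $\mathbf X_i$. Thus $\ker\delta=\operatorname{im}\partial$.

Cylinders show that $q\delta=0$. If $\partial_iW=\emptyset$ and $V$ is a null-bordism of $W$ in $\mathbf X$, then $V$ is a bordism in $\mathbf X'$ from $W$ to $\pm\partial_iV$. Thus $\ker q=\operatorname{im}\delta$.

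Clearly $\partial q=0$. Suppose $N=\partial_iW$ has a null-bordism $U$ in $\mathbf X_i$. Then $W\cup_N(-U)$ is a cycle in $\mathbf X'$. Let $\Pi$ be a pentagon, and glue $W\times[0,1]$ and $U\times[0,1]$ to $N\times\Pi$ along two nonadjacent sides of $\Pi$. The result is a bordism in $\mathbf X$ from $W\cup_N(-U)$ to $W$, with $i$-th face $U$.

For the metric, give $\Pi$ a metric of product form near its sides, with the two gluing sides of equal length. Scale it until the product metric on $\partial_+N\times\Pi$ is psc, and use cylinders of matching length. ∎

The next lemma is a special case of Stolz's observation that $R_n(X)$ depends only on $\pi_1X$. We include the proof. From here to the end of Section 5, $\Gamma$ denotes a finite abelian group.

**Lemma 4.2.** *For $n\ge6$, the projection $R_n(B\Gamma\times BS^1)\to R_n(B\Gamma)$ is injective.*

*Proof.* It suffices to prove this before localization. Let $W$ represent a class in the kernel. By interior surgeries we may assume that $W$ is connected and $\pi_1W\to\Gamma$ is an isomorphism.

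Let $V$ be a null-bordism over $B\Gamma$. Then $\partial V=W\cup W_+$, where $W_+$ has a psc metric extending the one on $\partial W$. By interior surgeries, make $V$ connected with $\pi_1V=\Gamma$ and $\pi_2V=0$. This is possible because $V$ is spin, $\dim V\ge7$, and $\Gamma$ is finite.

Now $(V,W)$ is $2$-connected. By Wall's geometrical connectivity theorem [W], $V$ has a handle decomposition relative to $W$ with all indices at least three. Dually, $W$ arises from $W_+$ by interior surgeries of codimension at least three.

Hence the metric on $\partial W$ extends to a psc metric on $W$ itself. Then $W\times[0,1]$ is a null-bordism over $B\Gamma\times BS^1$, with psc face $\partial W\times[0,1]\cup W\times\{1\}$. ∎

**Lemma 4.3 (shear identity).** *Let $y\in R_n(B\Gamma)$ with $n\ge6$, and let $\chi:\Gamma\to C$ be a homomorphism. Then $y\times e$ is fixed by the automorphism $(\gamma,c)\mapsto(\gamma,c+\chi(\gamma))$ of $\Gamma\times C$.*

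*Proof.* A cycle in $B\Gamma\times BS^1$ is a cycle $W$ in $B\Gamma$ together with a principal circle bundle $Q\to W$. The circle bundle $Q/C\to W$ has spin total space, and it carries the principal $C$-bundle $Q\to Q/C$.

Over $\partial W$, a connection metric on $Q/C$ with sufficiently short fibres is psc by O'Neill's formula. Its isotopy class is independent of the choices. The same construction applies to bordisms, so it defines
$$\operatorname{tr}:R_n(B\Gamma\times BS^1)\to R_{n+1}(B\Gamma\times BC).$$

Let $W$ represent $y$, and let $Q_\chi$ be the flat bundle with holonomy $\chi$. Then $Q_\chi/C=W\times(S^1/C)$, with a product metric on the boundary. The monodromy of $Q_\chi\to Q_\chi/C$ is $\chi$ along $W$ and the generator along the circle. So $\operatorname{tr}[W,Q_\chi]$ is the sheared class, while $\operatorname{tr}[W,Q_0]=y\times e$. By Lemma 4.2, $[W,Q_\chi]=[W,Q_0]$. ∎

A class is *reduced* in a factor $BC$ if it is killed by the map collapsing that factor to the base point.

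**Lemma 4.4.** *Let $y\in R_n(B\Gamma\times BC)$ be reduced in $BC$, with $n\ge6$. Interchanging the two factors $BC$ sends $y\times e$ to $-y\times e$.*

*Proof.* For $v,w\in C^2$, let $[v,w]$ be the image of $y\times e$ under
$$\Gamma\times C\times C\to\Gamma\times C^2,\qquad(\gamma,c,c')\mapsto(\gamma,cv+c'w).$$
This is additive in $w$, because the class of the circle in $\Omega_1(BC^2)=C^2$ is $w$. Lemma 4.3 gives $[v+w,w]=[v,w]$, and reducedness gives $[0,w]=0$. Therefore
$$0=[0,v+w]=[v+w,v+w]=[v+w,v]+[v+w,w]=[w,v]+[v,w].$$
Take $v,w$ to be the standard basis. ∎

## 5. Theorem C for $m=p^a$, $a\ge2$

We realize the relation $t^m-1=\sum_{l\geq1}\binom ml(t-1)^l=0$ in $\mathbb Z[C]$ geometrically. We then show that its coefficients annihilate powers of $e$ in $R_*$.

The ads used below come from Beilinson's description of truncated group rings by relative homology [DG, §3]. The idea of exploiting a failure of functorial splitting in group homology was suggested by Petrov's work [P]. No result of either paper is needed.

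### Dilated simplices

Take the bar model of $ES^1$, a contractible topological abelian group containing $S^1$. Then $K=ES^1/C$ is a topological abelian group and a model of $BC$. Its subgroup $\mathbb T=S^1/C\cong\mathbb R/\mathbb Z$ represents $e$. Define ads
$$\mathbf P_j=\Big(\Big\{x\in K^{j+1}:\sum_{i=0}^j x_i=0\Big\};\ \{x_0=0\},\dots,\{x_j=0\}\Big),$$
$$\mathbf S_j=\big(K^j;\ \{x_0=0\},\dots,\{x_{j-1}=0\}\big).$$
Forgetting the last subspace of $\mathbf P_j$ gives $\mathbf S_j$, and the ad induced on that subspace is $\mathbf P_{j-1}$. So for $j\geq1$ Lemma 4.1 gives long exact sequences
$$R_n(\mathbf P_{j-1}\times B\Gamma)\xrightarrow{\delta}R_n(\mathbf S_j\times B\Gamma)\xrightarrow{q}R_n(\mathbf P_j\times B\Gamma)\xrightarrow{\partial}R_{n-1}(\mathbf P_{j-1}\times B\Gamma). \tag{4}$$
Also $R_*(\mathbf P_0\times B\Gamma)=0$, since $\mathbf P_0=(\mathrm{pt};\mathrm{pt})$.

For an integer $d\ge0$, let $\sigma_j(d)\in\Omega_j(\mathbf P_j)$ be represented, in barycentric coordinates, by
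$$\Delta^j\to\mathbb T^{j+1}\subset K^{j+1},\qquad (u_0,\dots,u_j)\mapsto(du_0,\dots,du_j).$$
Define the finite differences
$$\beta_{j,l}=\sum_{d=0}^l(-1)^{l-d}\binom ld\sigma_j(d).$$
Taking the last face gives
$$\partial\beta_{j,l}=\pm\beta_{j-1,l}. \tag{5}$$

**Lemma 5.1.** *For $j\ge1$ we have $\beta_{j,j}=\pm q(e^j)$ and*
$$\sum_{l=1}^j\binom ml\beta_{j,l}=0.$$

*Proof.* First work in the ad defined like $\mathbf P_j$ with $\mathbb T$ in place of $K$. Its total space is a $j$-torus. The complement of the subspaces consists of the $j$ open cells
$$\Big\{x\in(0,1)^{j+1}:\sum_i x_i=\kappa\Big\},\qquad \kappa=1,\dots,j.$$
Collapsing the subspaces gives a wedge of $j$-spheres. So a $j$-dimensional bordism class is determined by its degrees over these cells.

The preimages under $\sigma_j(d)$ of a point of cell $\kappa$ correspond to $(j+1)$-tuples of nonnegative integers with sum $d-\kappa$. All count with the same sign. With a suitable orientation, the degree is thus
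$$\binom{d-\kappa+j}{j}.$$
For all $d\ge0$ this is given by one polynomial in $d$, with leading term $d^j/j!$. Its $j$-th difference is $1$ and its higher differences vanish. So $\beta_{j,j}$ is the class of the whole torus, and $\beta_{j,l}=0$ for $l>j$. Also $\beta_{j,0}=\sigma_j(0)=0$. Newton's interpolation formula gives
$$\sigma_j(m)=\sum_{l=1}^j\binom ml\beta_{j,l}.$$

It remains to show that $\sigma_j(m)=0$ over $K$. Any loop $\gamma:[0,1]\to K$ based at $0$ defines a map of ads
$$\Delta^j\to\mathbf P_j,\qquad u\mapsto\big(\gamma(t_{i+1})-\gamma(t_i)\big)_{i=0}^j,\quad\text{where } t_i=\sum_{l<i}u_l.$$
Homotopic loops give homotopic maps, and $\gamma(t)=dt$ gives $\sigma_j(d)$. For $d=m$ this loop is null-homotopic in $K$. Hence $\sigma_j(m)=\sigma_j(0)=0$. ∎

### Multiplying by circles

**Lemma 5.2.** *The classes in $R_n(K^j\times B\Gamma)$ that are reduced in all $j$ factors $K$ map isomorphically onto $R_n(\mathbf S_j\times B\Gamma)$. If $y$ is such a class and $n\ge6$, then*
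$$y\times e^j=e^j\times y'\quad\text{in }R_{n+j}(K^j\times B\Gamma\times K^j)$$
*for some $y'\in R_n(B\Gamma\times K^j)$.*

*Proof.* Let $\pi_i$ set the $i$-th coordinate to zero. It retracts $K^j$ onto $\{x_i=0\}$ and preserves the other subspaces. Add the subspaces one at a time. At each step the sequence of Lemma 4.1 splits, so
$$R_n(\mathbf S_j\times B\Gamma)=R_n(K^j\times B\Gamma)\Big/\sum_i\operatorname{im}\pi_i.$$
The $\pi_i$ are commuting idempotents, and the first claim follows.

By Lemma 4.4, interchanging the $i$-th factors of the two copies of $K^j$ changes the sign of $y\times e^j$. Performing all $j$ interchanges gives the second claim. ∎

**Lemma 5.3.** *Let $z\in R_n(\mathbf P_j\times B\Gamma)$ with $n\ge j+5$, and put $b=\binom{j+1}2$. There are classes $c_l\in R_*(B\Gamma\times K^b)$ such that*
$$z\times e^b=\sum_{l=1}^j\beta_{j,l}\times c_l.$$

*Proof.* We use induction on $j$. For $j=0$ the group is zero.

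Let $j\geq1$. Apply the induction hypothesis to $\partial z$ and use (5). We obtain classes $c'_l$ such that
$$z\times e^{\binom j2}-\sum_{l=1}^{j-1}\beta_{j,l}\times c'_l\in\ker\partial.$$
By (4), with $\Gamma$ replaced by $\Gamma\times C^{\binom j2}$, this class is $q(y)$ for some $y$ of degree at least six. Lemmas 5.2 and 5.1 give
$$q(y)\times e^j=q(e^j\times y')=\pm\beta_{j,j}\times y'.$$
Since $\binom j2+j=b$, the claim follows. ∎

**Proposition 5.4.** *Let $s\ge6$ and $1\le j\le m$. Suppose $\binom ml e^s=0$ in $R_s(K^s)$ for all $1\le l<j$. Then*
$$\binom mj e^{s'}=0\ \text{ in }R_{s'}(K^{s'}),\qquad s'=s+\binom{j+1}2.$$

*Proof.* Multiply the relation of Lemma 5.1 by $e^s$. In $R_{j+s}(\mathbf P_j\times K^s)$ the terms with $l<j$ vanish by hypothesis. Hence
$$q\Big(\binom mj e^j\times e^s\Big)=0.$$
By (4), $\binom mj e^j\times e^s=\delta z$ for some $z\in R_{j+s}(\mathbf P_{j-1}\times K^s)$.

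By Lemma 5.3, $z\times e^{\binom j2}$ is a sum of classes $\beta_{j-1,l}\times c_l$. By (5) each of these lies in the image of $\partial$, so it is killed by $\delta$. Therefore
$$\binom mj e^j\times e^{s+\binom j2}=0\quad\text{in }R_{s'}\big(\mathbf S_j\times K^{s+\binom j2}\big).$$
This class is reduced in the first $j$ factors. By Lemma 5.2 it already vanishes in $R_{s'}(K^{s'})$. ∎

*Proof of Theorem C for $a\ge2$.* Put $s_0=6$ and $s_i=s_{i-1}+\binom{p^i+1}2$. We claim that
$$p^{a-i}e^{s_i}=0\quad\text{in }R_{s_i}(K^{s_i}),\qquad 0\le i\le a.$$
For $i=0$ this follows from $me=0$. For $1\le l\le m$, the $p$-adic valuation of $\binom ml$ is $a-v_p(l)$. So the claim for $i-1$ gives the hypothesis of Proposition 5.4 with $j=p^i$, and its conclusion is the claim for $i$.

Thus $e^{s_a}$ is positive. Finally, since $p\ge3$ and $m\ge9$,
$$s_a=6+\frac12\sum_{i=1}^a(p^{2i}+p^i)\le 6+\frac9{16}m^2+\frac34m\le m^2.\qquad∎$$

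## 6. Proofs of Theorem A and Corollary B

In this section bordism is not localized. Write $\mathfrak B$ for oriented bordism if $M$ is nonspin, and for spin bordism if $M$ is spin. In the spin case $\alpha(M)=0$ is necessary by the Lichnerowicz–Hitchin theorem, and we assume it.

Odd-degree covers of nonspin manifolds are nonspin. In the spin case, a connected cover $\overline M\to M$ of degree $D$ satisfies
$$\alpha(\overline M)=D\,\alpha(M). \tag{6}$$
Indeed, $B\pi$ is $\mathbb Z_{(2)}$-acyclic, so $M\to B\pi$ is $2$-locally bordant to the constant map, and $KO_n$ has no odd torsion.

**Step 1: $\pi=P$ is an abelian $p$-group.** Alternative 1 is covered by (H1) and (H2), so assume alternative 2.

Write $P=\bigoplus_{i=1}^r\mathbb Z/m_i$, with generators $g_i$ and coordinate classes $\xi_i\in H^1(BP;\mathbb Z/m_i)$. For each $n$-element set $I\subset\{1,\dots,r\}$, define:

* $T_I\to BP$, the torus on the generators $g_i$, $i\in I$, with the spin structure of Theorem C;
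* $m_I=\min_{i\in I}m_i$;
* $\xi_I=\prod_{i\in I}\xi_i\in H^n(BP;\mathbb Z/m_I)$.

At least $n-\operatorname{rk}(p^aP)\ge\nu(p^a)$ of the generators $g_i$, $i\in I$, have order dividing $p^a$. By Theorem C, naturality and products, every $[T_I]$ is positive.

Let $h\in H_n(BP)$ be the image of the fundamental class of $M$. Choose integers $b_I\equiv\langle\xi_I,h\rangle \pmod{m_I}$, and put $h'=h-\sum_I b_I[T_I]$. Every $\xi_I$ vanishes on $h'$.

We claim that every $n$-fold product of classes in $H^1(BP;\mathbb Z/p^\ell)$ vanishes on $h'$. This cohomology group is generated by classes $\xi'_i$, obtained from $\xi_i$ by reduction or by inclusion of coefficients. Squares vanish because $p$ is odd. So it suffices to consider $\prod_{i\in I}\xi'_i$.

* If $p^\ell\le m_I$, this product is a reduction of $\xi_I$.
* If $p^\ell>m_I$, let $\iota:\mathbb Z/m_I\to\mathbb Z/p^\ell$ be the inclusion. The identity $\iota_*(x)\cup y=\iota_*(x\cup(y\bmod m_I))$ shows that the product is a multiple of $\iota_*\xi_I$.

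This proves the claim.

By surgeries of dimensions zero and one on the disjoint union, represent $[M]-\sum_I b_I[T_I]\in\mathfrak B_n(BP)$ by a connected manifold $M'$ with $\pi_1M'=P$. The claim shows that $M'$ is $p$-atoral.

If $M$ is spin, then $\alpha(M')=\alpha(M)=0$, since the tori bound. If $M$ is nonspin, it contains an embedded $2$-sphere with nontrivial normal bundle. The surgeries can avoid this sphere, so $M'$ is nonspin. By (H1) or (H2), $M'$ admits a psc metric.

Hence $[M]=[M']+\sum_I b_I[T_I]$ is positive, and the bordism theorem applies.

**Step 2: the general case.** We use the transfer argument of Kwasik and Schultz [KS]. For every prime $p$, the Sylow cover $M_p$ admits a psc metric. This follows from Step 1 if $p$ divides $|\pi|$, and from the simply connected case otherwise.

Let $t_p$ be the endomorphism of $\mathfrak B_n(B\pi)$ that replaces a manifold by its cover induced from $BP_p\to B\pi$. It comes from a stable self-map of $B\pi_+$ which acts on homology as multiplication by $[\pi:P_p]$. So $t_p$ is an isomorphism after localization at $p$.

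Let $A$ be the quotient of $\mathfrak B_n(B\pi)$ by the positive classes. Since $t_p$ preserves positivity, it induces a surjective endomorphism of the finitely generated $\mathbb Z_{(p)}$-module $A_{(p)}$. Such an endomorphism is injective. As $t_p[M]=[M_p]$ is positive, $[M]$ vanishes in $A_{(p)}$.

This holds for all primes, so $[M]=0$ in $A$. The bordism theorem completes the proof of Theorem A. ∎

*Proof of Corollary B.* For part 1, apply alternative 2 with $p^a$ equal to the exponent of $P_p$, noting that $\nu(p^a)\le E^2$.

For part 2, take $a=1$. If $M$ is spin and its universal cover admits a psc metric, then $\alpha(M)=0$ by (6).

For part 3, perform spin surgeries on $T^n$ killing $p\mathbb Z^n\subset\pi_1T^n$. The result is bordant to $T^n$ over $B(\mathbb Z/p)^n$, hence is $p$-toral. It admits a psc metric by Theorem C and the bordism theorem. ∎

## References

[BR] B. Botvinnik, J. Rosenberg, *Positive scalar curvature for manifolds with elementary abelian fundamental group*, Proc. Amer. Math. Soc. 133 (2005), 545–556.

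[DG] P. Deligne, A. Goncharov, *Groupes fondamentaux motiviques de Tate mixte*, Ann. Sci. École Norm. Sup. 38 (2005), 1–56.

[GH] M. Gromov, B. Hanke, *Torsion obstructions to positive scalar curvature*, SIGMA 20 (2024), 069.

[GL] M. Gromov, H. B. Lawson, *The classification of simply connected manifolds of positive scalar curvature*, Ann. of Math. 111 (1980), 423–434.

[H08] B. Hanke, *Positive scalar curvature with symmetry*, J. Reine Angew. Math. 614 (2008), 73–115; arXiv:math/0512284.

[H16] B. Hanke, *Bordism of elementary abelian groups via inessential Brown–Peterson homology*, J. Topol. 9 (2016), 725–746; arXiv:1503.04563.

[H21] B. Hanke, *Positive scalar curvature on manifolds with odd order abelian fundamental groups*, Geom. Topol. 25 (2021), 497–546; arXiv:1908.00944.

[J] M. Joachim, *Toral classes and the Gromov–Lawson–Rosenberg conjecture for elementary abelian 2-groups*, Arch. Math. 83 (2004), 461–466.

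[KS] S. Kwasik, R. Schultz, *Positive scalar curvature and periodic fundamental groups*, Comment. Math. Helv. 65 (1990), 271–286.

[P] A. Petrov, *Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator*, arXiv:2302.11389.

[RS] J. Rosenberg, S. Stolz, *Metrics of positive scalar curvature and connections with surgery*, in: Surveys on Surgery Theory, Vol. 2, Ann. of Math. Stud. 149 (2001), 353–386.

[S92] S. Stolz, *Simply connected manifolds of positive scalar curvature*, Ann. of Math. 136 (1992), 511–540.

[S98] S. Stolz, *Concordance classes of positive scalar curvature metrics*, preprint, 1998.

[SZ] T. Schick, V. F. Zenobi, *Positive scalar curvature due to the cokernel of the classifying map*, SIGMA 16 (2020), 129.

[W] C. T. C. Wall, *Geometrical connectivity I*, J. London Math. Soc. (2) 3 (1971), 597–604.
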